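\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\PSL}{\operatorname{PSL}(2,\R)}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{conv}{Convention}

\begin{document}

\title[Shortest geodesics of fibered 3-manifolds]{Siegel--Veech constants and the shortest geodesics of fibered hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the limit law of the systole of a hyperbolic mapping torus with closed fiber of genus $g\geq2$, when the monodromy is chosen uniformly among the pseudo-Anosov classes of dilatation at most $e^L$. The systole has order $\log L/L^2$. Its limit law is a Weibull law, whose parameter is an explicit combination of area Siegel--Veech constants. More generally, the complex lengths of the shortest geodesics converge to a Poisson process.
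\end{abstract}

\maketitle

\section{Introduction}

\subsection{Periodic orbits and mapping tori}
Let $S$ be a closed oriented surface of genus $g\geq2$, and let $h=6g-6$. The group $\PSL$ acts on the moduli space $\cQ$ of holomorphic quadratic differentials of area one on $S$, preserving the Masur--Veech probability measure $\mu$. The subgroup $g_t=\operatorname{diag}(e^t,e^{-t})$ is the Teichm\"uller flow.

A periodic orbit $\gamma$ of period $|\gamma|$ determines a conjugacy class of pseudo-Anosov mapping classes of dilatation $e^{|\gamma|}$. If the differentials of $\gamma$ have automorphisms there are several such classes, and we choose any one. The mapping torus $M_\gamma$ is hyperbolic by Thurston's theorem \cite{Th}. Each closed geodesic of $M_\gamma$ has a \emph{complex length} $\ell+i\theta$, where $\ell$ is its length and $\theta\in(-\pi,\pi]$ is its rotation angle. The smallest length is the \emph{systole} $\sys M_\gamma$, which is twice the injectivity radius.

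Let $\cP(L)$ be the finite set of periodic orbits of period at most $L$. In this paper we describe the shortest geodesics of $M_\gamma$ for $\gamma$ uniformly distributed in $\cP(L)$.

\subsection{Cylinders and their types}
The answer is expressed through maximal flat cylinders. For almost every $q\in\cQ$, each boundary component of a cylinder $C$ contains one or two zeros of $q$. It contains two exactly when the part of the surface on that side is a torus with one hole (\S\ref{ss:MV}). If $k_1,k_2$ are these numbers of zeros, we call
\[b_C=\frac2{k_1}+\frac2{k_2}\in\{2,3,4\}\]
the \emph{type} of $C$. Type $2$ occurs only for $g=2$, and type $3$ only for $g\geq3$.

Let $N_b(q,R)$ be the sum of the areas of the unoriented cylinders of type $b$ and circumference at most $R$. By \cite{Ve,EMa} there are \emph{area Siegel--Veech constants} $c_b$ such that
\[\int N_b(q,R)\,\dd\mu(q)=c_b\,\pi R^2.\]
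Their sum is the constant $c_{area}$ of the principal stratum. Goujard \cite{Go} expressed them in terms of volumes of strata.

\subsection{Principal results}

\begin{theorem}\label{th:sys}
Let $\gamma$ be uniformly distributed in $\cP(L)$. For every $x>0$,
\[\lim_{L\to\infty}\mathbb P\Big(\sys M_\gamma>x\,\frac{\log L}{L^2}\Big)=e^{-K_g\sqrt x},\qquad K_g=4\sum_b\frac{c_b}{\sqrt b}.\]
\end{theorem}

For example $K_2=(18+\sqrt2)/(3\pi^2)$, and $K_g\to1/2$ as $g\to\infty$ (\S\ref{s:values}). Theorem \ref{th:sys} is a consequence of the following statement, which also describes the rotation angles.

\begin{theorem}\label{th:poisson}
To each unoriented primitive closed geodesic of $M_\gamma$, of complex length $\ell+i\theta$, associate the point
\[\Big(\frac{L^2\ell}{\log L},\ \frac{L\theta}{2\pi}\Big).\]
Let $\Pi_b$ be independent Poisson processes on $\R$ with intensities $2c_b\,\dd s$. For every $x>0$, the finite set of these points lying in $[0,x]\times\R$ converges in law, as $L\to\infty$, to
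\[\bigcup_b\ \{(bs^2,s):\ s\in\Pi_b,\ bs^2\leq x\}.\]
\end{theorem}

Indeed, the number of points of the limit is a Poisson variable of mean $K_g\sqrt x$. The rescaled complex lengths thus lie on two parabolas. The proof shows that the parabola records whether or not the geodesic, seen in the fiber, cuts off a handle.

\subsection{Historical remarks}
Rivin \cite{Ri} raised the question of the injectivity radius of a random mapping torus. For the $n$-th step of a random walk on the mapping class group he conjectured the order $1/\log^2n$. Sisto and Taylor \cite{ST} proved this, up to multiplicative constants, for closed fibers and finitely supported symmetric generating walks.

The other standard model, counting by dilatation, was studied by Baik, Gekhtman and Hamenst\"adt \cite{BGH} for the first Laplace eigenvalue, and by Futer, Taylor and Worden \cite{FTW} for veering triangulations. We know of no earlier determination of the order of the systole in this model. The Length Bound Theorem \cite{Min,BCM}, which is the geometric tool of \cite{ST}, determines lengths only up to multiplicative constants, so it cannot give a limit law by itself.

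Deep excursions of random Teichm\"uller geodesics were studied by Masur \cite{Mas93}, and Gadre \cite{Ga1,Ga2} related them to Siegel--Veech constants. For the modular surface, the law of the deepest excursion is due to Pollicott \cite{Po}. The energy estimate of \S\ref{ss:energy} is a form of the geometric inflexibility of McMullen \cite{Mc} and of Brock and Bromberg \cite{BB}, based on the identity of Hodgson and Kerckhoff \cite{HK}. The flow box argument of \S\ref{ss:coupling} follows the method of Margulis \cite{Mar}.

\subsection{Structure of the paper}
Section \ref{s:pre} states the known results that we use and outlines the proof. Section \ref{s:annulus} computes the modulus of the annular cover of a cylinder, and Section \ref{s:var} bounds the variation of a complex length. Section \ref{s:deep} combines them to compute the complex length of the core of a typical deep cylinder. Section \ref{s:poisson} proves a Poisson law for twists, and Section \ref{s:proof} proves Theorem \ref{th:poisson}. Section \ref{s:values} gives values of $K_g$.

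\section{Preliminaries}\label{s:pre}

\begin{conv}
The constants in $\lesssim$, $\asymp$, $O(\cdot)$, and the small constants $c>0$, depend only on $g$ unless stated otherwise. A \emph{curve} is an isotopy class of essential simple closed curves. We write $X_t$ for the marked Riemann surface underlying $g_tq$. The distance in the curve graph is $d_S$, a Riemann surface being represented by a shortest curve.
\end{conv}

\begin{conv}
A \emph{straight annulus} is a set $\{y_0<\Im\zeta<y_1\}/\Z$. Its modulus is its height $y_1-y_0$. On it, $\dd A$ is Lebesgue measure and $d=d(\zeta)$ is the distance to the boundary.
\end{conv}

\subsection{The Masur--Veech measure}\label{ss:MV}
We use the following results.

\smallskip
(F1) \cite{MZ}, \cite[\S\S4.1, 5.2]{Go}. For almost every $q$ the zeros are simple, and every cylinder $C$ has the following properties. Its closure is an embedded annulus, and every saddle connection parallel to $C$ lies in $\partial C$. A component of $\partial C$ contains two zeros if it bounds a torus with one hole, and one zero otherwise.

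(F2) \cite{MS}, \cite[Theorem 1.1]{Do}. The differentials with a saddle connection of length at most $\varepsilon$ have measure $O(\varepsilon^2)$. Those with two non-parallel saddle connections of lengths at most $\varepsilon$ and $\delta$ have measure $O(\varepsilon^2\delta^2)$.

(F3) The action of $\PSL$ has a spectral gap \cite{AR,AG}. By the transfer principle \cite{Ne} and the Kunze--Stein inequality, averaging against a probability density $f$ on $\PSL$ has norm $O(\|f\|_\infty^c)$ on the functions of mean zero in $L^2(\mu)$.

(F4) \cite{EMi,Ha}. We have $|\cP(L)|\sim e^{hL}/(hL)$. The sum of the arc length measures of the orbits in $\cP(L)$, multiplied by $he^{-hL}$, converges weakly to $\mu$.
\smallskip

We often apply (F3) to the law of $o\,g_t\,o'$, where $o,o'$ are independent and uniform in a fixed compact neighborhood of the identity. Its density is $O(e^{-2|t|})$. Note also that cylinders of modulus larger than $1$ have disjoint cores, so a surface has at most $3g-3$ of them.

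\subsection{The twist of a cylinder}
Let $C$ be a cylinder of area $a$ whose core has holonomy $\pm(x,y)$, with $xy\neq0$. Define its \emph{time} and its \emph{twist} by
\[t_C=\frac12\log\Big|\frac yx\Big|,\qquad n_C=\frac a{xy}.\]
On $g_tq$ its squared circumference is $2|xy|\cosh2(t-t_C)$. Its modulus is therefore largest at time $t_C$, where it equals $|n_C|/2$.

\begin{lemma}\label{lem:intensity}
For every measurable $\psi\geq0$,
\[\int\sum_C\psi(t_C,1/n_C,b_C)\,\dd\mu=\sum_b2c_b\int_{\R^2}\psi(t,s,b)\,\dd t\,\dd s.\]
\end{lemma}

\begin{proof}
Apply the Siegel--Veech formula \cite{Ve} to the cylinders of type $b$ with area in a given Borel set. It shows that the mean distribution of holonomy and area, tested on functions even in the holonomy, is a product $\dd x\,\dd y\,\sigma_b(\dd a)$, with $\int a\,\sigma_b(\dd a)=c_b$. The map $(x,y)\mapsto(t,xy)$ is two-to-one with Jacobian $1$, and $\dd(xy)=a\,\dd s$.
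\end{proof}

\subsection{Teichm\"uller geodesics}
Let $(Y_t)$ be a Teichm\"uller geodesic. For a curve $\alpha$, let $d_\alpha$ be the distance between the projections of its two foliations to the annulus around $\alpha$.

\smallskip
(F5) \cite{MM,DDM}. The projection to the curve graph is coarsely Lipschitz, and $d_S(Y_r,Y_t)\geq d_S(Y_r,Y_s)+d_S(Y_s,Y_t)-O(1)$ for $r\leq s\leq t$. A long enough segment that spends a given positive proportion of its time in a given thick part has $d_S$ between its endpoints bounded below linearly in its length.

(F6) \cite[\S\S3, 7]{Ra}. If $d_\alpha$ is large, the minimal hyperbolic length of $\alpha$ along $(Y_t)$ is $O(1/d_\alpha)$. If two geodesic segments have their endpoints in a given thick part, and corresponding endpoints are at distance at most $1$, then the segments stay at bounded distance at equal times.
\smallskip

The next lemma is a variant of the large deviation estimate of Athreya \cite{At}.

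\begin{lemma}\label{lem:progress}
We have $\mu\{q:\ d_S(X_0,X_T)<cT\}\lesssim e^{-cT}$.
\end{lemma}

\begin{proof}
Let $w_j=o_jg_\tau o_j'$, where the $o_j,o_j'$ are independent and uniform in a small neighborhood of the identity. By (F3) we can fix $\tau$ so large that the Markov operator $P$ of this walk has norm at most $1/100$ on functions of mean zero.

Let $E\subset\cQ$ be a thin part of measure at most $1/100$. Then $\|1_EP^j1_E\|\leq1/50$ for all $j\geq1$. Hence, for $q$ of law $\mu$, the points $w_j\cdots w_1q$ lie in $E$ at $p$ prescribed times with probability at most $50^{1-p}$. They lie in $E$ for at least half of the times $j\leq k$ with probability at most $50\,(2/\sqrt{50})^k$.

In the hyperbolic plane the walk is a broken geodesic with long sides and angles close to $\pi$. So there are a rotation $r$ and times $T_j$, depending only on the walk, with $\tau/2\leq T_{j+1}-T_j\leq2\tau$, such that $w_j\cdots w_1$ is at bounded distance from $g_{T_j}r$. The differential $rq$ has law $\mu$. Outside an event of exponentially small probability, its geodesic spends a definite proportion of $[0,T]$ in a fixed thick part. We conclude by (F5).
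\end{proof}

\subsection{Kleinian surface groups}
Let $Q(X,Y)$ be the quasi-Fuchsian manifold with conformal boundary $X\sqcup\overline Y$.

\smallskip
(F7) \cite{EM}, \cite[Theorem 7.16]{BB}. The convex core of $Q(X,Y)$ is bounded by two pleated surfaces, whose intrinsic metrics are at bounded Teichm\"uller distance from $X$ and $Y$. Two loops of bounded length in $Q(X,Y)$, homotopic to curves $\alpha$ and $\alpha'$, are at distance at least $c\,d_S(\alpha,\alpha')-O(1)$.

(F8) If $\varphi$ is the monodromy of $\gamma$, the groups of $Q(\varphi^{-k}Y,\varphi^kY)$ converge algebraically to the fiber group of $M_\gamma$ \cite{Th,Mc}. The volume of $M_\gamma$ is $O(|\gamma|)$ \cite{KM}. By the filling theorem \cite{Ca}, every point of $M_\gamma$ lies on a loop of bounded length homotopic to a curve of the fiber. Hence every short enough primitive closed geodesic is homotopic to such a curve.

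(F9) Length Bound Theorem \cite{BCM}, with \cite[Theorem 9.1]{Min}. Let $\alpha$ be a curve of the fiber that is short enough in $M_\gamma$, and let $\omega=2\pi i/(\ell+i\theta)$. Then $\Im\omega\gtrsim1$ and $|\Re\omega|\lesssim d_\alpha+\Im\omega$.

\subsection{General strategy}
If $\omega=2\pi i/(\ell+i\theta)$, then
\begin{equation}\label{eq:ltheta}
\ell=\frac{2\pi\Im\omega}{|\omega|^2},\qquad\theta=\frac{2\pi\Re\omega}{|\omega|^2}.
\end{equation}
By Lemma \ref{lem:intensity}, the largest twists seen in time $L$ have order $L$. We will show that the core of a typical cylinder with such a twist $n$ satisfies
\[\omega=n+\frac{ib}{2\pi}\log L+o(\log L).\]
The difficulty is the imaginary part, which is much smaller than the real part. We treat $\omega$ as a function of two points of the Teichm\"uller disc. On the diagonal it is a modulus, which we compute by flat geometry. The mean value property carries this value to the average over pairs of endpoints, and a gradient estimate shows that the fluctuations around the average are negligible.

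\section{The annular cover of a cylinder}\label{s:annulus}

\subsection{Embeddings of annuli}
By its Fourier expansion, a bounded holomorphic function on a straight annulus differs from its mean over horizontal circles by $O(e^{-2\pi d})$, for $d\geq1$.

Let $f$ be a conformal embedding of a straight annulus into $\C/\Z$, homotopic to the inclusion. By Koebe's theorem $f''/f'$ is bounded for $d\geq1/2$. Its mean is zero, because $f'$ has winding number zero. Since $f'$ has mean $1$, we obtain for $d\geq1$
\begin{equation}\label{eq:koebe}
f'=1+O(e^{-2\pi d}),\qquad f=\zeta+\mathrm{const}+O(e^{-2\pi d}).
\end{equation}
In particular the image contains a straight annulus whose height is smaller by only $O(1)$.

\subsection{The modulus of the cover}
Let $q$ be a differential of area one on $X$, and let $\alpha$ be a curve of flat length $l$. Let $C$ be its maximal cylinder; we put $\Mod C=0$ if there is none. The annular cover of $X$ associated with $\alpha$ is a straight annulus of height
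\[m(X)=\pi/\ell_X(\alpha)\geq\Mod C,\]
where $\ell_X$ is hyperbolic length. Let $\beta_q=\bar q/|q|$. If $q=F\,\dd\zeta^2$, we identify $\beta_q$ with the function $\overline F/|F|$.

\begin{proposition}\label{prop:collar}
\begin{enumerate}
\item We have $m(X)\leq\Mod C+\frac2\pi\log^+\frac1l+O(1)$.
\item Suppose that $C$ is horizontal. Let $B$ be a straight annulus of height $m(X)-O(1)$, conformally and essentially embedded in the annular cover. Then $\int_B\beta_q\,\dd A=\Mod C+O(1)$.
\item Suppose that $C$ is as in \emph{(F1)} and that $\Mod C$ is large enough. Suppose that $2l\leq\delta\leq1/2$ and that every saddle connection shorter than $\delta$ lies in $\partial C$. Then
\[m(X)=\Mod C+\frac{b_C}{2\pi}\log\frac1l+O\Big(\log\frac1\delta\Big).\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $q_\alpha$ be the Jenkins--Strebel differential on $X$ with a single cylinder $B_0$, of core $\alpha$ and circumference $1$. By the collar lemma, $B_0$ is a straight annulus of height $m(X)-O(1)$. On $B_0$ we have $q=F\,\dd\zeta^2$, where $F=q/q_\alpha$ is a meromorphic function on $X$ of degree at most $4g-4$.

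Cut $B_0$ along the horizontal circles through the zeros of $F$. This gives at most $4g-3$ pieces. We may assume that one of them has large height, since otherwise $m(X)=O(1)$. On each piece, $F$ has no zero and is constant or $(4g-4)$-valent. So $F'/F$ is bounded for $d\geq1/2$ \cite[Theorem 5.1]{Hay}, and on this piece
\begin{equation}\label{eq:monomial}
F=\mathrm{const}\cdot e^{-2\pi ik\zeta}\big(1+O(e^{-2\pi d})\big),\qquad k\in\Z,\quad d\geq1.
\end{equation}
Going upwards, $k$ increases by the number of zeros crossed. So the integers $k$ are bounded, and at most one piece has $k=0$.

Let $H_0$ be the height of that piece, with $H_0=0$ if there is none. On it the flat coordinate $\int\sqrt F\,\dd\zeta$, divided by its period, is $\zeta+\mathrm{const}+O(e^{-2\pi d})$. Thus the piece contains a flat cylinder of modulus $H_0-O(1)$. Conversely, apply \eqref{eq:koebe} to the lifts of $C$ and $B_0$ to the cover. It shows that $C$ contains a straight subannulus of $B_0$ of height $\Mod C-O(1)$, on which $k=0$. Hence $H_0=\Mod C+O(1)$.

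\emph{Proof of (2).} By \eqref{eq:monomial}, each piece with $k\neq0$ contributes $O(1)$ to $\int_{B_0}\beta_q\,\dd A$. Since $C$ is horizontal, the piece with $k=0$ contributes $H_0+O(1)$. By \eqref{eq:koebe}, the integrals over $B_0$ and over $B$ both equal the integral over the whole cover, up to $O(1)$.

\emph{Proof of (1).} The function $\phi(y)=\frac12\int_0^1\log|F(x+iy)|\,\dd x$ is convex and piecewise linear, with slopes $\pi k$. Since the area is one, $\phi\leq O(1)$ at distance at least $1$ from the ends of $B_0$. A circle with $d\geq1$ has flat length $\asymp e^\phi$, and this length is at least $l$. As the slopes are bounded, $\phi\geq\log l-O(1)$ everywhere. Therefore, for $j\geq1$, the pieces with $k\geq j$ have total height at most
\begin{equation}\label{eq:height}
\frac1{\pi j}\log^+\frac1l+O(1).
\end{equation}
The same holds for the pieces with $k\leq-j$. Taking $j=1$ gives (1).

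\emph{Proof of (3).} Suppose that the upper boundary of $C$ contains two zeros, and that a piece with $k=1$ has large height $H$. Exactly one zero lies between its middle circle and a circle inside $C$. So the upper boundary of $C$ lies neither entirely below nor entirely above the middle circle, and must meet it. By \eqref{eq:monomial} this boundary then has length $\gtrsim e^{\pi H/2}l$. Its length is $l$, so $H=O(1)$. The lower boundary is treated in the same way. We can thus use \eqref{eq:height} with $j=k_1$ on one side and $j=k_2$ on the other, which gives the upper bound.

For the lower bound, work in the annular cover. A zero outside $\overline C$ and at distance less than $\delta/2$ from it would give a saddle connection shorter than $\delta$ leaving $\partial C$. There is no such saddle connection, since $\overline C$ is embedded in $X$. The exterior angle at each boundary zero is $2\pi$. So for $r<\delta/2$ the curve at distance $r$ from the $i$-th boundary has length $l+\pi k_ir$. The length--area inequality gives
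\[m(X)\geq\Mod C+\sum_{i=1,2}\int_0^{\delta/2}\frac{\dd r}{l+\pi k_ir}\geq\Mod C+\frac{b_C}{2\pi}\log\frac\delta l.\qedhere\]
\end{proof}

\section{Variation of the complex length}\label{s:var}

\subsection{The quotient torus}
Fix a curve $\alpha$. Its complex length $\lambda$ in $Q(X,Y)$, continued analytically from the diagonal, is holomorphic in $X$ and antiholomorphic in $Y$. Put $\omega(X,Y)=2\pi i/\lambda$. Then
\[\omega(X,X)=2i\,m(X),\qquad\omega(Y,X)=-\overline{\omega(X,Y)}.\]

Normalize the group so that $\alpha$ acts by $Z\mapsto e^\lambda Z$, and write $Z=e^{\lambda\zeta}$. The quotient of $\C^*$ by $\alpha$ is the torus $\T=\C/(\Z+\omega\Z)$, of area $\Im\omega$. The limit set projects to two closed curves in $\T$. Their complement consists of the annular covers of $X$ and $\overline Y$, whose cores are homotopic to $\R/\Z$. This gives Bers's inequality
\begin{equation}\label{eq:bers}
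\Im\omega\geq m(X)+m(Y).
\end{equation}

Deform $X$ by a Beltrami differential $\beta$, lifted to the sphere and extended by zero. The variation of the modulus of a torus gives
\begin{equation}\label{eq:rauch}
\dot\omega=-2i\int_\T\beta\,\dd A.
\end{equation}

\begin{proposition}\label{prop:var}
There is a constant $A_0$ with the following property. Suppose that $|\omega|\geq A_0$. Let $\beta$ be a Beltrami differential on the sphere, invariant under the group of $Q(X,Y)$, with $|\beta|\leq1$.
\begin{enumerate}
\item If $E\subset\T$ is the union of the horizontal circles that meet the limit set, then $\big|\int_E\beta\,\dd A\big|\lesssim\log(2+\operatorname{area}E)$.
\item If $D=\min(d_S(\alpha,X),d_S(\alpha,Y))\geq A_0$, then $\big|\int_\T\beta\,\dd A\big|\lesssim(\Im\omega)^{1/2}e^{-cD}$.
\end{enumerate}
\end{proposition}

The rest of this section proves the proposition.

\subsection{The energy of a deformation}\label{ss:energy}
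Use coordinates $(Z,H)\in\C\times\R_{>0}$ on hyperbolic space. For $0\leq j\leq4$ put
\[\Phi_j(Z,H)=\int_\C\beta(Z+s)\,\frac{H^{6-j}\,\bar s^{\,j}}{(H^2+|s|^2)^4}\,\dd A(s).\]
These functions are bounded. Define a function $e$, and a vector field $J$ with orthonormal components $J_1,J_2,J_H$, by
\begin{gather*}
e=\sum_{j=0}^4\binom4j|\Phi_j|^2,\\
J_H=\sum_{j=0}^3\binom3j\big(|\Phi_j|^2-|\Phi_{j+1}|^2\big),\qquad J_1-iJ_2=-2\sum_{j=0}^3\binom3j\overline{\Phi_j}\,\Phi_{j+1}.
\end{gather*}

Both commute with M\"obius transformations of $\beta$. This is clear for affine maps. Under the stabilizer $\mathrm{SU}(2)$ of $(0,1)$, a change of variables shows that the $\Phi_j(0,1)$ transform as the components of a symmetric tensor in $\operatorname{Sym}^4\C^2$. Then $e$ is its squared norm, and $J$ is its contraction with its conjugate through the Hopf map. The Hopf map sends $(1,\bar s)$ to $(-2s,1-|s|^2)$, which is a tangent vector pointing away from the boundary point $s$, so it is equivariant. Hence $e$ and $J$ descend to $Q(X,Y)$.

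Differentiating the kernels gives, for $0\leq j\leq3$,
\[H\partial_H\Phi_j=j\Phi_j+2H\partial_{\bar Z}\Phi_{j+1},\qquad H\partial_H\Phi_{j+1}=(5-j)\Phi_{j+1}-2H\partial_Z\Phi_j.\]
We substitute in $\operatorname{div}J=H\partial_HJ_H-2J_H+H(\partial_1J_1+\partial_2J_2)$ and obtain
\[\operatorname{div}J=\sum_{j=0}^3\binom3j\big((2j-2)|\Phi_j|^2-(8-2j)|\Phi_{j+1}|^2\big)=-2e.\]
Also $|J|\leq e$, by the triangle inequality. So every compactly supported Lipschitz function $\psi\geq0$ on $Q(X,Y)$ satisfies
\begin{equation}\label{eq:flux}
2\int\psi\,e\leq\int|\nabla\psi|\,e.
\end{equation}

\begin{lemma}\label{lem:decay}
The $r$-neighborhood of the boundary of the convex core has volume $O(e^{2r})$. If $\rho$ is the distance to the complement of the convex core, then $\int_{\rho>r}e\lesssim e^{-2r}$ for $r\geq0$.
\end{lemma}

\begin{proof}
Lift a boundary surface to a $1$-Lipschitz equivariant map from the hyperbolic plane. If a point is within $r$ of the image, then a unit disc is mapped into the ball of radius $r+1$ about this point. Integrate over a fundamental domain and unfold. The volume of the neighborhood is then at most a constant times the area of the surface times the volume of that ball. This is the first claim.

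Put $I(r)=\int_{\rho>r}e$. Inequality \eqref{eq:flux} with $\psi=\min(\rho,1)$ and the first claim give $I(0)=O(1)$. With $\psi=\min(1,(\rho-r)^+/s)$ it gives $(1+2s)I(r+s)\leq I(r)$. Iterate and let $s\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:var}}
For $\zeta\in\T$ and $t>0$ consider the point
\[p(\zeta,t)=\big(e^{\lambda\zeta},\ t\,|\lambda e^{\lambda\zeta}|\big),\]
taken modulo $\alpha$. In these coordinates the volume element is $t^{-3}\,\dd A\,\dd t$. Fix $t_0$ large, and then $A_0$ so large that $t_0|\lambda|$ is small. The points with $t\geq t_0$, together with the axis, form a tube whose points are moved by $O(1/t_0)$ under $\alpha$. By the Margulis lemma this tube embeds in the manifold. For $E\subset\T$ let
\begin{equation}\label{eq:shell}
W_E=p(E\times[t_0,2t_0]),\qquad\text{so that}\quad\Vol W_E\asymp\operatorname{area}E.
\end{equation}

Write $\beta$ in the coordinate $\zeta$, and let $t\in[t_0,2t_0]$. Up to a factor of modulus one, $\Phi_0(p(\zeta,t))$ is a convolution $\int k_t(s)\beta(\zeta+s)\,\dd A(s)$ over $\C/\omega\Z$. Substituting $Z=e^{\lambda s}$ in the definition of $\Phi_0$ gives
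\[\int k_t\,\dd A=\frac\pi3+O(t|\lambda|),\qquad\int|s|\,|k_t(s)|\,\dd A\lesssim t,\]
where $s$ is the representative with $|\Im\lambda s|\leq\pi$. If $E$ is a union of at most two horizontal annuli, translating $E$ by $s$ changes $\int_E\beta\,\dd A$ by at most $4|s|$. Integrating the convolution over $E$ and over $t$, we get
\begin{equation}\label{eq:conv}
\Big|\int_E\beta\,\dd A\Big|\lesssim1+\int_{W_E}\sqrt e,\qquad\Big|\int_\T\beta\,\dd A\Big|\lesssim\int_{W_\T}\sqrt e.
\end{equation}

The set $E$ of (1) has this form, and each of its points is within distance $1$ of a limit point. Vertical lines over limit points lie in the convex hull. So $W_E$ lies within bounded distance of the convex core.

By Lemma \ref{lem:decay}, the part of $W_E$ where $\rho=0$ has bounded volume. By the same lemma and the Cauchy--Schwarz inequality, each layer $j<\rho\leq j+1$ contributes $O(e^je^{-j})=O(1)$ to $\int_{W_E}\sqrt e$. The part where $\rho>r$ contributes $O((\operatorname{area}E)^{1/2}e^{-r})$. Taking $r=\log(2+\operatorname{area}E)$ proves (1).

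For (2), every point of the tube lies on a loop of bounded length homotopic to $\alpha$. Every point of the boundary of the core lies on a loop of bounded length whose class is at bounded $d_S$-distance from $X$ or $Y$. By (F7), the tube is at distance at least $cD-O(1)$ from this boundary. It is connected and contains a closed geodesic, so it lies inside the core. Now (2) follows from \eqref{eq:conv}, Lemma \ref{lem:decay} and the Cauchy--Schwarz inequality. \qed

\section{The complex length of a deep cylinder}\label{s:deep}

\subsection{Restriction to a Teichm\"uller disc}
Let $C$ be a cylinder of $q$, of area $a$ and core $\alpha$. Choose $q_*$ in the $\PSL$-orbit of $q$ so that $C$ has holonomy $(1,0)$ on $q_*$. For $\Im z>0$, let $X(z)$ be the Riemann surface of
\[q_z=\begin{pmatrix}1&\Re z\\0&\Im z\end{pmatrix}q_*.\]
On $q_z$ the cylinder $C$ is horizontal and has modulus $a\Im z$. We measure distances in this half-plane with the Teichm\"uller metric.

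If $q=\left(\begin{smallmatrix}x&x'\\y&y'\end{smallmatrix}\right)q_*$, the geodesic of $q$ is the half-circle going from $y'/y$ to $x'/x$. Its top is reached at time $t_C$, and $a(y'/y-x'/x)=n_C$. So its points $z_\pm$ at times $t_C\pm R$ satisfy
\begin{equation}\label{eq:ends}
a(z_--\overline{z_+})=n_C+O(|n_C|e^{-2R}).
\end{equation}

Define
\[G(z,w)=\omega\big(X(z),X(w)\big)-a(z-\bar w),\qquad u=\Im G.\]
The function $u$ is harmonic in each variable, and $u\geq0$ by \eqref{eq:bers}. On the diagonal,
\begin{equation}\label{eq:diag}
G(z,z)=2i\big(m(X(z))-a\Im z\big).
\end{equation}

\begin{lemma}\label{lem:grad}
We have $\Im z\,|\partial_zG|+\Im w\,|\partial_{\bar w}G|\lesssim\log(e+u)$.
\end{lemma}

\begin{proof}
By symmetry it is enough to treat $\partial_z$. If $|\omega|<A_0$, the Schwarz lemma gives $\Im z\,|\partial_zG|\leq u\leq A_0$. So suppose $|\omega|\geq A_0$.

The vector $\partial_z$ is represented by the Beltrami differential $-\beta_{q_z}/(2i\Im z)$. By \eqref{eq:rauch},
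\[\Im z\;\partial_zG=\int_\T\beta_{q_z}\,\dd A-a\Im z.\]
The complement of the set $E$ of Proposition \ref{prop:var} consists of two straight annuli $B$ and $B'$, possibly empty. They are contained in the annular covers of $X(z)$ and $\overline{X(w)}$ respectively. By \eqref{eq:koebe} their heights are $m(X(z))-O(1)$ and $m(X(w))-O(1)$. Hence $\operatorname{area}E\leq u+O(1)$.

The integral over $B'$ is zero. The integral over $B$ is $a\Im z+O(1)$ by Proposition \ref{prop:collar}(2). The integral over $E$ is $O(\log(e+u))$ by Proposition \ref{prop:var}(1).
\end{proof}

\begin{proposition}\label{prop:variance}
Let $z,w$ be independent and uniform on the circle of radius $R\geq1$ about $z_0$. Then
\[\mathbb E\,|G(z,w)-G(z_0,z_0)|^2\lesssim R\,\log^2\big(e+u(z_0,z_0)\big).\]
\end{proposition}

\begin{proof}
By Green's formula, a holomorphic function $f$ satisfies
\[\mathbb E\,|f(z)-f(z_0)|^2\lesssim R\,\sup_{r\leq R}\ \mathbb E_r\,|\Im z\;f'(z)|^2,\]
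where $\mathbb E_r$ is the mean over the circle of radius $r$. Apply this to $f=G(\cdot,w)$. The function $\log^2(e+u)$ is concave in $u\geq0$. So Lemma \ref{lem:grad}, Jensen's inequality and the mean value property give
\[\mathbb E_z|G(z,w)-G(z_0,w)|^2\lesssim R\log^2\big(e+u(z_0,w)\big).\]
Average over $w$ and use Jensen's inequality again. The difference $G(z_0,w)-G(z_0,z_0)$ is bounded in the same way.
\end{proof}

\subsection{Regular cylinders}
From now on $L$ is large, and
\[\Lambda=\log L,\qquad N=L\Lambda^{-2/3},\qquad R=A_1\Lambda,\]
where $A_1\geq1$ is a constant fixed in Proposition \ref{prop:good}. We call a cylinder $C$ \emph{deep} if $|n_C|\geq N$. We call it \emph{regular} if its core satisfies
\[\Big|\,\omega(X_{t_C-R},X_{t_C+R})-n_C-\frac{ib_C}{2\pi}\Lambda\,\Big|\leq2\Lambda^{0.95}.\]

\begin{proposition}\label{prop:good}
For $A_1$ large enough, the following properties hold with $\mu$-probability tending to one as $L\to\infty$.
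\begin{enumerate}
\item $d_S(X_s,X_t)\geq c(t-s)$ whenever $0\leq s\leq t\leq L$ and $t-s\geq R$.
\item For $0\leq t\leq L$, no saddle connection of $g_tq$ is shorter than $1/L$.
\item Every deep cylinder with $t_C\in[0,L]$ is regular.
\end{enumerate}
\end{proposition}

\begin{proof}
Properties (1) and (2) follow from Lemma \ref{lem:progress} and (F2), by a union bound over integer times.

For (3), call a cylinder \emph{bad} if it is deep, not regular, and $t_C\in[0,1]$. By invariance under $g_t$, it is enough to show that the mean number of bad cylinders is $o(1/L)$. Let $o$ be uniform in the set of elements of $\PSL$ that move the base point by at most $1$. By invariance of $\mu$, this mean equals
\begin{equation}\label{eq:transport}
\int\sum_{C\subset q}\mathbb P_o\big(oC\text{ is bad on }oq\big)\,\dd\mu(q).
\end{equation}
Only cylinders of modulus $\gtrsim N$ on $q$ contribute. There are at most $3g-3$ of them, and their circumferences $l$ are $O(N^{-1/2})$. By (F2), the integrand is supported on a set of measure $O(1/N)$.

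Discard the $q$ for which such a cylinder has $l<N^{-1/2}/\Lambda$, or for which some saddle connection outside its boundary is shorter than $1/\Lambda$. By (F1) and (F2), these $q$ contribute $O(1/(N\Lambda^2))$ to \eqref{eq:transport}.

For the remaining pairs $(q,C)$, let $z_0$ be the point of the half-plane corresponding to $q$. We have $\log(1/l)=\Lambda/2+O(\log\Lambda)$. Proposition \ref{prop:collar}(3) and \eqref{eq:diag} give
\[G(z_0,z_0)=\frac{ib_C}{2\pi}\Lambda+O(\log\Lambda).\]
Let $z$ and $w$ be the points at distance $R$ from $z_0$ in the directions of the backward and forward endpoints of the geodesic of $oq$. This geodesic passes within distance $1$ of $z_0$. So the law of $(z,w)$ has bounded density with respect to the law of two independent uniform points on the circle. By Proposition \ref{prop:variance} and Chebyshev's inequality,
\begin{equation}\label{eq:cheb}
|G(z,w)-G(z_0,z_0)|\leq\Lambda^{0.95}
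\end{equation}
except with probability $O(\Lambda^{-0.9}\log^2\Lambda)=O(\Lambda^{-0.8})$.

Suppose that \eqref{eq:cheb} holds and that $oC$ is deep, with time in $[0,1]$. The points $z_-,z_+$ of \eqref{eq:ends} are at bounded distance from $z,w$. By Harnack's inequality $u=O(\Lambda)$ along the way, so Lemma \ref{lem:grad} gives $G(z_-,z_+)=G(z,w)+O(\log\Lambda)$. The twist of $oC$ is $O(l^{-2})=O(L\Lambda^2)$, so the error in \eqref{eq:ends} tends to zero. Hence $oC$ is regular.

Thus \eqref{eq:transport} is $O(\Lambda^{-0.8}/N)=O(\Lambda^{-2/15}/L)$.
\end{proof}

\section{The Poisson law for twists}\label{s:poisson}

Consider the point process
\[\Xi_L(q)=\sum_C\delta_{(t_C/L,\ L/n_C,\ b_C)}.\]
By Lemma \ref{lem:intensity}, its mean is the measure $\Theta$ given by $2c_b\,\dd\tau\,\dd s$ on the sheet $b$, for every $L$. We show that it is asymptotically Poisson, and asymptotically independent of the two ends of the orbit segment.

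\begin{proposition}\label{prop:poisson}
Let $K\subset\cQ$ be measurable. Let $\psi\geq0$ be a finite combination of indicators of compact boxes in $(0,1)\times\R^*\times\{2,3,4\}$. Then, uniformly for $T=L+O(1)$,
\[\int1_K(q)\,1_K(g_Tq)\,e^{-\Xi_L(q)(\psi)}\,\dd\mu\ \longrightarrow\ \mu(K)^2\exp\Big(-\int(1-e^{-\psi})\,\dd\Theta\Big).\]
\end{proposition}

In this section the constants may depend on $\psi$. Let $u_s^+$ and $u_s^-$ be the upper and lower unipotent subgroups.

\begin{lemma}\label{lem:mixing}
Let $F_L,F_L'$ be functions on $\cQ$ bounded by $1$. Suppose that $\|F_L\circ u_s^+-F_L\|_1$ and $\|F_L'\circ u_s^--F_L'\|_1$ tend to zero for every $s$. Suppose also that $\lim_{t\to0}\limsup_L\|F_L'\circ g_t-F_L'\|_1=0$. Then $\int F_LF_L'-\int F_L\int F_L'\to0$.
\end{lemma}

\begin{proof}
Choose $s,s',t$ uniformly with $|s|\leq A$, $|s'|\leq1$ and $|t|\leq\eta\leq1$. By the hypotheses, $\int F_LF_L'$ differs from the mean of $\int F_L\cdot(F_L'\circ g_tu_{s'}^-u_s^+)$ by an amount whose upper limit tends to zero with $\eta$, whatever $A$ is. The law of $g_tu_{s'}^-u_s^+$ has density $O(1/(A\eta))$. Apply (F3), and let $A\to\infty$ and then $\eta\to0$.
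\end{proof}

\begin{lemma}\label{lem:pairs}
Let $I\subset(0,1)$ be an interval. The mean number of pairs of distinct points of $\Xi_L$ in the support of $\psi$, with first coordinates in $I$, is $O(|I|^2)+o(1)$.
\end{lemma}

\begin{proof}
Let $H_j$ count the cylinders with $t_C\in[j,j+1]$ whose point has its last two coordinates in the projection of the support. Let $E$ be the set of differentials having a cylinder of modulus at least $cL$, so that $\mu(E)\lesssim1/L$. For $c$ small we have $H_0(q)\lesssim1_E(oq)$ for all $o$ in a fixed neighborhood of the identity. Hence (F3) gives
\[\int H_iH_j\,\dd\mu\lesssim L^{-2}+e^{-c|i-j|}L^{-1}.\]
The terms with $|i-j|\geq A$ therefore contribute $O(|I|^2+e^{-cA})+o(1)$.

A pair with $|i-j|<A$ gives two cylinders of circumference $O_A(L^{-1/2})$ on $g_iq$. They are not parallel, by (F1). By (F2), these pairs contribute $O_A(L\cdot L^{-2})$. Let $A\to\infty$.
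\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poisson}]
Divide $(0,1)$ into $k$ equal intervals, and remove a piece of length $k^{-2}$ from both ends of each. Let $Z_1,\dots,Z_k$ be the contributions of the remaining intervals $I_1,\dots,I_k$ to $\Xi_L(\psi)$. By Lemma \ref{lem:intensity}, replacing $\Xi_L(\psi)$ by $\sum Z_j$ changes the integral by $O(1/k)$.

The factors $1_K,e^{-Z_1},\dots,e^{-Z_k},1_K\circ g_T$ are separated by time gaps of length at least $L/k^2-O(1)$. Move the origin of time to the middle of one gap. Let $F_L$ be the product of the earlier factors, and $F_L'$ the next factor. We check the hypotheses of Lemma \ref{lem:mixing}.

A cylinder counted in $F_L$ has $|y/x|$ exponentially small in $L$. So $u_s^+$ changes its time by $o(1)$ and multiplies its twist by $1+o(1)$. By Lemma \ref{lem:intensity}, the mean number of cylinders whose contribution changes tends to zero. The first factor is now $1_K\circ g_{-T'}$ with $T'\to\infty$, and $g_{-T'}u_s^+g_{T'}$ tends to the identity. Since the action on $L^1(\mu)$ is continuous, $F_L$ satisfies the hypothesis. The same argument applies to $F_L'$ and $u_s^-$. Finally, $g_t$ changes a factor $e^{-Z_j}$ by $O(|t|/L)$ in $L^1$, and changes the last factor by $\|1_K\circ g_t-1_K\|_1$.

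Applying Lemma \ref{lem:mixing} at each gap, we find that the integral is
\[\mu(K)^2\prod_j\int e^{-Z_j}\,\dd\mu+O(1/k)+o(1).\]
By Lemmas \ref{lem:intensity} and \ref{lem:pairs},
\[\int e^{-Z_j}\,\dd\mu=1-\int_{\tau\in I_j}(1-e^{-\psi})\,\dd\Theta+O(k^{-2})+o(1).\]
Let $L\to\infty$ and then $k\to\infty$.
\end{proof}

\section{Periodic orbits}\label{s:proof}

\subsection{Coupling with the Masur--Veech measure}\label{ss:coupling}
A \emph{pointed orbit} is an orbit $\gamma$ chosen uniformly in $\cP(L)$, together with a uniformly chosen origin on it. We denote by $(Y_t)$ a lift to Teichm\"uller space, with $Y_0$ at the origin.

\begin{proposition}\label{prop:coupling}
For every $\eta>0$ there are a set $K$ with $\mu(K)>0$, a compact interval $J$ and a constant $D$ with the following property. Let $(q,T)$ have law proportional to
\begin{equation}\label{eq:law}
e^{hT}\,1_K(q)\,1_K(g_Tq)\,\dd\mu(q)\,\dd T,\qquad T\in L+J.
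\end{equation}
For $L$ large, $(q,T)$ can be coupled with a pointed orbit so that the following holds with probability at least $1-\eta$. We have $|\gamma|\geq L-D$, and for suitable lifts the Teichm\"uller distance from $X_t$ to $Y_t$ is at most $D$ for all $t\in[0,L]$.
\end{proposition}

\begin{proof}
\emph{The flow box.} A marked differential of area one is a filling pair $(\xi_q,\xi_q^*)$ of measured foliations with $i(\xi_q,\xi_q^*)=1$, and $g_t$ acts by $(e^t,e^{-t})$. The measure $\mu$ is induced by the product of two Thurston measures \cite{Mir}.

Choose $q_0$ in the principal stratum, with trivial stabilizer in the mapping class group modulo its center. Let $|\cdot|$ be the square root of extremal length on its Riemann surface. Let $\nu$ be the measure induced by the Thurston measure on the sphere $|\xi|=1$. In the coordinates
\[(\xi,\xi^*,s)\mapsto\big(e^s\xi,\ e^{-s}\xi^*/i(\xi,\xi^*)\big),\qquad|\xi|=|\xi^*|=1,\]
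the measure $\mu$ is a constant multiple of $i(\xi,\xi^*)^{-h}\,\dd\nu\,\dd\nu\,\dd s$. A mapping class $\varphi$ acts on the sphere with Jacobian $|\varphi\xi|^{-h}$.

Let $\delta$ be small. Take a box $B=V\times V^*\times[0,\delta]$, where $V,V^*$ are small closed balls with $\nu$-null boundary about the two foliations of $q_0$. We require that $B$ embeds in $\cQ$ and that $|\log i|\leq\delta$ on $V\times V^*$. By \cite{Mas82} there is a compact set $K$ in the interior of $B$, with $\mu(K)\geq(1-\delta)\mu(B)$, all of whose foliations are minimal, filling and uniquely ergodic. Put $J=[-1/\delta,-\sqrt\delta]$.

\emph{Closing.} Suppose that $q\in K$ and $q'=\varphi^{-1}g_Tq\in K$. For every measured foliation $\xi$,
\[i(e^{-T}\varphi\xi,\xi_q^*)=i(\xi,\xi_{q'}^*),\qquad i(e^{-T}\varphi\xi,\xi_q)=e^{-2T}i(\xi,\xi_{q'}).\]
By compactness of $K$ and unique ergodicity, it follows that
\[e^{-T}\varphi\xi-i(\xi,\xi_{q'}^*)\,\xi_q\longrightarrow0\qquad(T\to\infty),\]
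uniformly in $q,q'\in K$ and $|\xi|=1$. So for $T$ large $\varphi$ maps $V$ into itself. Similarly $\varphi^{-1}$ maps $V^*$ into itself. By Brouwer's theorem, $\varphi$ fixes a point of $V$ and a point of $V^*$, and it multiplies the first by $e^{T+O(\delta)}$. Thus $\varphi$ is pseudo-Anosov, its axis crosses $B$, and its translation length is $T+O(\delta)\leq L$. By (F6), this axis stays at bounded distance from $X_t$ for $0\leq t\leq T$.

\emph{Counting.} Fix $\varphi$, and consider the pairs $(q,T)$ that produce it. Write $q=(\xi,\xi^*,s)$ and $q'=(\xi',\xi'^*,s')$. Then $\xi=\varphi\xi'/|\varphi\xi'|$ and $T=s'-s+\log|\varphi\xi'|$. So for given $q$ the time $T$ ranges over an interval of length at most $\delta$, and $e^{hT}\leq e^{h\delta}|\varphi\xi'|^h$. The last factor cancels the Jacobian. Hence \eqref{eq:law} gives mass at most $(1+O(\delta))\,\delta\mu(B)$ to each $\varphi$.

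By mixing, the total mass of \eqref{eq:law} is $(1+O(\sqrt\delta))\,\mu(B)^2e^{hL}/h$ for $L$ large. By (F4), proper powers contribute a negligible mass. The other classes $\varphi$ correspond injectively to pairs formed by an orbit of $\cP(L)$ and one of its crossings of $B$. By (F4) again, the number of such pairs is $\sim\mu(B)e^{hL}/(h\delta)$. Each pair thus has at most $1+O(\sqrt\delta)$ times its uniform probability. So the law of the pair is within $O(\sqrt\delta)$ of the uniform law in total variation.

\emph{Choice of the origin.} Starting from a uniform pair, choose a uniform point of the crossing, and move it back by a uniform time in $[0,A]$. With respect to arc length on the union of the orbits, the resulting point has density proportional to $A^{-1}\int_0^A1_B\circ g_s\,\dd s$. For $A$ large, this function is close to the constant $\mu(B)$ in $L^1(\mu)$, by the ergodic theorem. It is continuous almost everywhere, so by (F4) the same holds for normalized arc length when $L$ is large. Since most periods are $L-o(L)$, the resulting law is close in total variation to that of a pointed orbit. It remains to choose $\delta$ small and then $A$ large.
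\end{proof}

\subsection{Proof of Theorem \ref{th:poisson}}
Fix $x$, $\eta$ and a small $\varepsilon>0$. The constants may now depend on these numbers. Let $q$ and $\gamma$ be coupled as in Proposition \ref{prop:coupling}, and let $\varphi$ be the monodromy, so that $\varphi Y_t=Y_{t+|\gamma|}$.

The law of $q$ has bounded density with respect to $\mu$. So the three properties of Proposition \ref{prop:good} hold with probability tending to one. We assume that they hold and that the coupling succeeds.

For each curve $\alpha$, choose a time $t(\alpha)$ at which its hyperbolic length on $Y_t$ is minimal, with $t(\varphi\alpha)=t(\alpha)+|\gamma|$. By (F8), each short primitive geodesic of $M_\gamma$ corresponds to one $\varphi$-orbit of curves. It therefore has a well defined time on the circle $\gamma$.

\subsubsection{Deep cylinders give short geodesics}\label{sss:direct}
Let $C$ be a deep cylinder of $q$ with core $\alpha$ and $t_C\in[\varepsilon L/2,(1-\varepsilon/2)L]$. The curve $\alpha$ is short on $X_{t_C}$. We claim that
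\begin{equation}\label{eq:far}
d_S(\alpha,Y_{t_C\pm s})\geq cs\qquad\text{for all }s\geq R.
\end{equation}
For $s\leq\varepsilon L/2$ this is property (1) of Proposition \ref{prop:good}. That property also gives $d_S(Y_0,Y_{|\gamma|})\geq cL$. The claim for larger $s$ follows from periodicity and the reverse triangle inequality in (F5).

Move the pair $(X_{t_C-R},X_{t_C+R})$ to $(Y_{t_C-R},Y_{t_C+R})$ along segments of length at most $D$. Then follow $(Y_{t_C-s},Y_{t_C+s})$ as $s\to\infty$. Since $C$ is regular, at the start we have $|\omega|\geq N/2$ and $\Im\omega\asymp\Lambda$. As long as $|\omega|\geq A_0$ and $\Im\omega\lesssim\Lambda$, formulas \eqref{eq:rauch}, \eqref{eq:far} and Proposition \ref{prop:var}(2) bound the total variation of $\omega$ by
\[O\Big(\Lambda^{1/2}\int_R^\infty e^{-cs}\,\dd s\Big)=o(1).\]
By continuity, these two conditions hold along the whole path.

By (F8), the complex length of $\alpha$ in $M_\gamma$ is therefore $2\pi i/\omega$, with $\omega=n_C+ib_C\Lambda/(2\pi)+o(\Lambda)$. Here we orient $M_\gamma$ as the limit of the quasi-Fuchsian manifolds; the limit process is symmetric, so this convention does not matter. Formula \eqref{eq:ltheta} gives
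\begin{equation}\label{eq:final}
\ell=(b_C+o(1))\frac{\Lambda}{n_C^2},\qquad\theta=\frac{2\pi+o(1)}{n_C}.
\end{equation}
Moreover $|t(\alpha)-t_C|\leq R$, by \eqref{eq:far}. In particular, distinct cylinders of this kind give distinct geodesics of $M_\gamma$.

\subsubsection{Short geodesics come from deep cylinders}\label{sss:converse}
Let $\alpha$ be a curve with length $\ell\leq x\Lambda/L^2$ in $M_\gamma$ and with $t=t(\alpha)\in[\varepsilon L,(1-\varepsilon)L]$. Put $\omega=2\pi i/(\ell+i\theta)$.

By (F9) and \eqref{eq:ltheta}, $|\omega|$ is large. The shell \eqref{eq:shell} therefore embeds in $M_\gamma$, and the volume bound in (F8) gives $\Im\omega\lesssim L$. Using (F9) again,
\[\frac{L^2}\Lambda\lesssim\frac1\ell\lesssim\Im\omega+\frac{d_\alpha^2}{\Im\omega}\lesssim L+d_\alpha^2.\]
So $d_\alpha\gtrsim L\Lambda^{-1/2}$. By (F6), $m(Y_t)\gtrsim L\Lambda^{-1/2}$, and the same bound holds for $m(X_t)$ since the two surfaces are at bounded distance.

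By property (2) of Proposition \ref{prop:good} and by Proposition \ref{prop:collar}(1), $\alpha$ is the core of a cylinder $C$ whose modulus on $g_tq$ is $\gtrsim L\Lambda^{-1/2}$. This cylinder is deep. Its circumference at time $t$ is at most $1$, and decreases exponentially in the direction of $t_C$. So property (2) gives $|t_C-t|\leq\Lambda+1$, and \S\ref{sss:direct} applies to $C$.

\subsubsection{Conclusion}
Integrate Proposition \ref{prop:poisson} over $T\in L+J$. Under the law \eqref{eq:law}, the process $\Xi_L$ converges on $(0,1)\times\R^*\times\{2,3,4\}$ to the Poisson process of intensity $\Theta$. The convergence extends across $s=0$. Indeed the density of $q$ is bounded, so by Lemma \ref{lem:intensity} the mean number of points with $|s|<\sigma$ is $O(\sigma)$.

Consider the geodesics of length at most $x\Lambda/L^2$ and time in $[\varepsilon L,(1-\varepsilon)L]$, and their points
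\[\Big(\frac{t(\alpha)}L,\ \frac{L^2\ell}\Lambda,\ \frac{L\theta}{2\pi}\Big).\]
By \S\ref{sss:direct}, \S\ref{sss:converse} and \eqref{eq:final}, these points agree up to $o(1)$ with the images of the points of $\Xi_L$ under $(\tau,s,b)\mapsto(\tau,bs^2,s)$. The only exceptions are points near the boundary of the region $\varepsilon\leq\tau\leq1-\varepsilon$, $bs^2\leq x$, and this boundary is $\Theta$-null. Since $\eta$ is arbitrary, for a pointed orbit these points converge in law to the image of the Poisson process restricted to that region.

It remains to treat the other times on the circle $\gamma$. With probability tending to one, they form an arc of length at most $3\varepsilon L$ around the origin. The law of a pointed orbit does not change when the origin is moved by $L/2$. So, by the convergence just proved, this arc contains the time of a geodesic of length at most $x\Lambda/L^2$ with probability at most $3\varepsilon K_g\sqrt x+o(1)$. Letting $\varepsilon\to0$ and forgetting the time coordinate proves Theorem \ref{th:poisson}, and with it Theorem \ref{th:sys}. \qed

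\section{Values of the constant}\label{s:values}

Let $k=4g-4$. We use the normalization of volumes of \cite{Go}. By \cite[Corollary 1]{Go}, the non-separating cylinders, which have type $4$, contribute
\[c^{ns}=\frac{k(k-1)}{(h-1)(h-2)}\cdot\frac{\Vol\cQ(1^{k-2},-1^2)}{\Vol\cQ(1^k)}\]
to $c_{area}$. For $g\geq3$ the same corollary gives
\[c_3=\frac{\pi^2}6\,k(k-1)(k-2)\,\frac{(h-5)!}{(h-1)!}\cdot\frac{\Vol\cQ(1^{k-3},-1)}{\Vol\cQ(1^k)},\qquad c_4=c_{area}-c_3.\]

\subsection{Genus 2}
The stratum is hyperelliptic. By \cite[\S5]{Go} we have $\Vol\cQ(1^2,-1^2)=\pi^4/3$, $\Vol\cQ(1^4)=\pi^6/15$ and $c_{area}=19/(6\pi^2)$. So $c_4=c^{ns}=3/\pi^2$ and $c_2=1/(6\pi^2)$, which gives
\[K_2=\frac{18+\sqrt2}{3\pi^2}\simeq0.656.\]

\subsection{Genus 3}
Every separating curve cuts off a handle, so $c_4=c^{ns}$. The volumes of $\cQ(1^5,-1)$, $\cQ(1^6,-1^2)$ and $\cQ(1^8)$ are $29\pi^8/840$, $337\pi^{10}/18144$ and $115\pi^{12}/33264$ \cite{Go,DGZZ}. We obtain
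\[c_3=\frac{203}{2875\,\pi^2},\qquad c_4=\frac{4718}{1725\,\pi^2},\qquad K_3=2c_4+\frac{4c_3}{\sqrt3}\simeq0.571.\]

\subsection{Large genus}
Aggarwal \cite{Ag} proved that $c_{area}\to1/4$, and his asymptotics for the volumes show that the ratio of volumes in $c_3$ stays bounded. Hence $c_3=O(1/g)$ and $K_g\to1/2$.

\begin{thebibliography}{DGZZ}
\bibitem[Ag]{Ag} A. Aggarwal, \emph{Large genus asymptotics for intersection numbers and principal strata volumes of quadratic differentials}, Invent. Math. 226 (2021).
\bibitem[At]{At} J. Athreya, \emph{Quantitative recurrence and large deviations for Teichm\"uller geodesic flow}, Geom. Dedicata 119 (2006).
\bibitem[AG]{AG} A. Avila, S. Gou\"ezel, \emph{Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow}, Ann. of Math. 178 (2013).
\bibitem[AR]{AR} A. Avila, M. J. Resende, \emph{Exponential mixing for the Teichm\"uller flow in the space of quadratic differentials}, Comment. Math. Helv. 87 (2012).
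\bibitem[BGH]{BGH} H. Baik, I. Gekhtman, U. Hamenst\"adt, \emph{The smallest positive eigenvalue of fibered hyperbolic 3-manifolds}, Proc. Lond. Math. Soc. 120 (2020).
\bibitem[BB]{BB} J. Brock, K. Bromberg, \emph{Geometric inflexibility and 3-manifolds that fiber over the circle}, J. Topol. 4 (2011).
\bibitem[BCM]{BCM} J. Brock, R. Canary, Y. Minsky, \emph{The classification of Kleinian surface groups, II}, Ann. of Math. 176 (2012).
\bibitem[Ca]{Ca} R. Canary, \emph{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology 35 (1996).
\bibitem[DGZZ]{DGZZ} V. Delecroix, E. Goujard, P. Zograf, A. Zorich, \emph{Masur--Veech volumes, frequencies of simple closed geodesics, and intersection numbers of moduli spaces of curves}, Duke Math. J. 170 (2021).
\bibitem[DDM]{DDM} S. Dowdall, M. Duchin, H. Masur, \emph{Statistical hyperbolicity in Teichm\"uller space}, Geom. Funct. Anal. 24 (2014).
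\bibitem[Do]{Do} B. Dozier, \emph{Measure bound for translation surfaces with short saddle connections}, Geom. Funct. Anal. 33 (2023).
\bibitem[EM]{EM} D. Epstein, A. Marden, \emph{Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces}, London Math. Soc. Lecture Note Ser. 111 (1987).
\bibitem[EMa]{EMa} A. Eskin, H. Masur, \emph{Asymptotic formulas on flat surfaces}, Ergodic Theory Dynam. Systems 21 (2001).
\bibitem[EMi]{EMi} A. Eskin, M. Mirzakhani, \emph{Counting closed geodesics in moduli space}, J. Mod. Dyn. 5 (2011).
\bibitem[FTW]{FTW} D. Futer, S. Taylor, W. Worden, \emph{Random veering triangulations are not geometric}, Groups Geom. Dyn. 14 (2020).
\bibitem[Ga1]{Ga1} V. Gadre, \emph{Partial sums of excursions along random geodesics and volume asymptotics for thin parts of moduli spaces of quadratic differentials}, J. Eur. Math. Soc. 19 (2017).
\bibitem[Ga2]{Ga2} V. Gadre, \emph{Trimmed sums of twists and the area Siegel--Veech constant}, preprint.
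\bibitem[Go]{Go} E. Goujard, \emph{Siegel--Veech constants for strata of moduli spaces of quadratic differentials}, Geom. Funct. Anal. 25 (2015).
\bibitem[Ha]{Ha} U. Hamenst\"adt, \emph{Bowen's construction for the Teichm\"uller flow}, J. Mod. Dyn. 7 (2013).
\bibitem[Hay]{Hay} W. Hayman, \emph{Multivalent functions}, 2nd ed., Cambridge Univ. Press, 1994.
\bibitem[HK]{HK} C. Hodgson, S. Kerckhoff, \emph{Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery}, J. Differential Geom. 48 (1998).
\bibitem[KM]{KM} S. Kojima, G. McShane, \emph{Normalized entropy versus volume for pseudo-Anosovs}, Geom. Topol. 22 (2018).
\bibitem[Mar]{Mar} G. Margulis, \emph{On some aspects of the theory of Anosov systems}, Springer, 2004.
\bibitem[Mas82]{Mas82} H. Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. 115 (1982).
\bibitem[Mas93]{Mas93} H. Masur, \emph{Logarithmic law for geodesics in moduli space}, Contemp. Math. 150 (1993).
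\bibitem[MM]{MM} H. Masur, Y. Minsky, \emph{Geometry of the complex of curves I}, Invent. Math. 138 (1999).
\bibitem[MS]{MS} H. Masur, J. Smillie, \emph{Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. 134 (1991).
\bibitem[MZ]{MZ} H. Masur, A. Zorich, \emph{Multiple saddle connections on flat surfaces and the principal boundary of the moduli spaces of quadratic differentials}, Geom. Funct. Anal. 18 (2008).
\bibitem[Mc]{Mc} C. McMullen, \emph{Renormalization and 3-manifolds which fiber over the circle}, Ann. of Math. Stud. 142, 1996.
\bibitem[Min]{Min} Y. Minsky, \emph{The classification of Kleinian surface groups, I}, Ann. of Math. 171 (2010).
\bibitem[Mir]{Mir} M. Mirzakhani, \emph{Ergodic theory of the earthquake flow}, Int. Math. Res. Not. (2008).
\bibitem[Ne]{Ne} A. Nevo, \emph{Spectral transfer and pointwise ergodic theorems for semi-simple Kazhdan groups}, Math. Res. Lett. 5 (1998).
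\bibitem[Po]{Po} M. Pollicott, \emph{Limiting distributions for geodesics excursions on the modular surface}, Contemp. Math. 484 (2009).
\bibitem[Ra]{Ra} K. Rafi, \emph{Hyperbolicity in Teichm\"uller space}, Geom. Topol. 18 (2014).
\bibitem[Ri]{Ri} I. Rivin, \emph{Statistics of random 3-manifolds occasionally fibering over the circle}, arXiv:1401.5736.
\bibitem[ST]{ST} A. Sisto, S. Taylor, \emph{Largest projections for random walks and shortest curves in random mapping tori}, Math. Res. Lett. 26 (2019).
\bibitem[Th]{Th} W. Thurston, \emph{Hyperbolic structures on 3-manifolds, II}, arXiv:math/9801045.
\bibitem[Ve]{Ve} W. Veech, \emph{Siegel measures}, Ann. of Math. 148 (1998).
\end{thebibliography}

\end{document}
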